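\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\symm}{\mathfrak{S}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\aaa}{\mathbf{a}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\Hom}{\mathrm{Hom}}
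\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Stir}{\mathrm{Stir}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\grk}{\mathrm{grk}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Soergel bimodules in superspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We categorify Hecke algebras with independent parameters in characteristic zero by attaching
anticommuting variables to some of the simple reflections.
The construction applies to type $B$, to the affine types $\widetilde{B}$ and $\widetilde{C}$,
and to every Coxeter group whose edge labels are all even or infinite. In particular it treats every
irreducible finite Coxeter group other than $F_4$.
The indecomposable objects give a self-dual basis of the Hecke algebra with positive structure constants.
In type $B$, the rings which Rhoades and Wilson attached to the superspace Vandermondes of the
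Delta Conjecture are multiplicity spaces in our category.
We use this to solve their problem of explaining the Poincar\'e duality of these rings geometrically:
each is the cohomology ring of the closed manifold of factorizations of a generic
$k \times k$ unitary matrix into $n$ reflections.
\end{abstract}

\maketitle

\section{Introduction}
\label{Introduction}

This paper uses anticommuting variables to carry Soergel's theory of bimodules over to Hecke algebras with
unequal parameters. We obtain
\begin{itemize}
\item a $\CC$-linear monoidal category whose Grothendieck ring is a Hecke algebra with several independent
parameters, and with it a positive self-dual basis of that algebra (Theorem~\ref{main-theorem}),
\item a realization of superspace Vandermonde rings as multiplicity spaces in the category of type $B$
(Theorem~\ref{multiplicity-theorem}), and
\item closed manifolds which have these rings as their cohomology (Theorem~\ref{geometry-theorem}).
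\end{itemize}

Let $\QQ[\xx_n, \bm{\theta}_n]$ be {\em superspace}, the tensor product of a polynomial ring on
$x_1, \dots, x_n$ with an exterior algebra on $\theta_1, \dots, \theta_n$. It acts on itself by
differentiation. Fix $1 \leq k \leq n$, put $r = n-k$, and let $\aaa = (k-1, \dots, k-1)$ have length $r$.
Rhoades and Wilson \cite{RW} introduced the {\em superspace Vandermonde}
\begin{equation}
\Delta_n(\aaa) := \sum_{w \in \symm_n} \sign(w) \, w \cdot
(x_1^{k-1} \cdots x_r^{k-1} x_{r+1}^{k-1} x_{r+2}^{k-2} \cdots x_n^0 \, \theta_1 \cdots \theta_r)
\end{equation}
and the quotient $R_n(\aaa)$ of superspace by its annihilator.
The part of $R_n(\aaa)$ of $\theta$-degree zero is the coinvariant ring of the Delta Conjecture. This is the
cohomology of the variety $X_{n,k}$ of $n$-tuples of lines spanning $\CC^k$ \cite{PR}.
The variety $X_{n,k}$ is noncompact for $k > 1$, but the whole ring $R_n(\aaa)$ satisfies a bigraded
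Poincar\'e duality. Rhoades and Wilson asked for a geometric enhancement of $X_{n,k}$ which accounts
for it \cite[\S 5.3]{RW}.

We will see that the two gradings of $R_n(\aaa)$ are the two parameters of the Hecke algebra of type $B_k$.
The category which expresses this exists for the following Coxeter systems.
We write $m(s,t)$ for the order of $st$.

\begin{defn}
\label{super-definition}
A {\em super Coxeter system} is a Coxeter system $(W,S)$ of finite rank with a partition
$S = S_b \sqcup S_f$ into {\em bosonic} and {\em fermionic} generators such that
\begin{enumerate}
\item $m(s,t) \in \{2,4,\infty\}$ for $s \in S_b$ and $t \in S_f$, and
\item $m(s,t)$ is even or infinite for distinct $s, t \in S_f$.
\end{enumerate}
Its Hecke algebra $\HHH$ has one parameter $q$ for the bosonic generators and a separate parameter $z_t$
for each fermionic generator $t$.
\end{defn}

In types $B_k$ and $\widetilde{B}_k$ we make the end node on the edge labeled $4$ fermionic. In type
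$\widetilde{C}_k$ we make both end nodes fermionic. If all labels are even or infinite, as for the dihedral
groups $I_2(2d)$, we make every node fermionic. In each of these cases $\HHH$ has the largest
possible number of independent parameters.

With unequal parameters, the Kazhdan--Lusztig basis has negative coefficients already in type $B_2$
\cite[Ch.~7]{Lusztig}. Our main result, Theorem~\ref{main-theorem}, identifies $\HHH$ with the split
Grothendieck ring of a $\CC$-linear category $\SSS$. The indecomposable objects of $\SSS$ give a basis
$\{C_w : w \in W\}$ of $\HHH$ with these properties.
\begin{itemize}
\item Up to a monomial factor, $C_w$ is fixed by the bar involution.
\item The coefficients of $C_w$ in the standard basis, and the structure constants of $\{C_w\}$, are Laurent
polynomials in $q$ and the $z_t$ with nonnegative coefficients.
\item If $w$ involves only bosonic generators, $C_w$ is the usual Kazhdan--Lusztig element.
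\end{itemize}

In type $B_k$ the category has a short description. Let $R = \CC[y_1, \dots, y_k]$. Consider bigraded
$R$-bimodules with anticommuting operators $\xi_0, \dots, \xi_{k-1}$, which act on tensor products by the signed
Leibniz rule. Then $\SSS$ is generated by Soergel's bimodules $R \otimes_{R^{s_i}} R$ for $\symm_k$, on which
every $\xi_j$ is zero, and by one new object
\begin{equation}
R \otimes {\textstyle\bigwedge}(\theta), \qquad \text{on which $\xi_j$ is multiplication by $y_1^j \theta$.}
\end{equation}
The superspace Vandermonde arises from the product $\xi_0 \xi_1 \cdots \xi_{k-1}$.

The same formulas occur in the topology of the unitary group $U(k)$. For a line $\ell \subseteq \CC^k$ and
$u \in S^1$, let $\varrho(\ell,u) \in U(k)$ be the {\em reflection} which scales $\ell$ by $u$ and fixes
$\ell^{\perp}$. We allow $u = 1$.

\begin{defn}
\label{manifold-definition}
Fix $g \in U(k)$ which does not have $1$ as an eigenvalue. Let
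\begin{equation*}
M_{n,k} := \{ (\ell_1,u_1, \dots, \ell_n,u_n) \in (\PP^{k-1} \times S^1)^n \,:\,
\varrho(\ell_1,u_1) \cdots \varrho(\ell_n,u_n) = g \}.
\end{equation*}
\end{defn}

Theorem~\ref{geometry-theorem} states that $M_{n,k}$ is a closed oriented manifold with
$H^{\bullet}(M_{n,k};\QQ) = R_n(\aaa)$. Forgetting the $u_i$ maps $M_{n,k}$ to $X_{n,k}$, and the action of
$\symm_n$ on $R_n(\aaa)$ comes from the Hurwitz action of the braid group on factorizations.

The equal parameter theory is due to Soergel \cite{Soergel} and to Elias and Williamson \cite{EWHodge}.
Certain special values of unequal parameters can be reached by folding \cite{Lusztig, Elias}.
The work closest to Theorem~\ref{main-theorem} is that of Elias and Williamson \cite{EWGradings}. They found
that in special positive characteristics (characteristic $2$ in type $B$) the ordinary Hecke category has an
additional grading, and so categorified the unequal parameter Hecke algebras of all finite and affine Weyl groups.
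For those groups, what is new here is a category in characteristic zero. This is why our basis extends the
Kazhdan--Lusztig basis of the bosonic subgroup rather than a $p$-canonical basis. Our construction also allows
arbitrary even labels. It does not reach the types $F_4$, $\widetilde{F}_4$ and $\widetilde{G}_2$.

Several of our tools are borrowed. Section~\ref{Categorification} adapts Libedinsky's light leaves
\cite{Libedinsky} and their use in \cite{EWCalculus, Abe}. Our operators $\psi^w$ are modeled on the
Schubert classes of Kostant and Kumar \cite{KK}. The signed braid relation of Section~\ref{Bimodules} occurs in
the extended nilHecke algebra of Naisse and Vaz \cite{NV}, and the proof of Proposition~\ref{braid-proposition}
contains a calculation with Rosso's quantum shuffles \cite{Rosso}. The manifold $M_{n,k}$ is a fiber of a real
Bott--Samelson map \cite{BS}. The dimension and a monomial basis of $R_n(\aaa)$ were found by algebraic
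methods in \cite{RW2}; we do not use these results.

{\bf Section~\ref{Background}} fixes notation. We define $\SSS$ in {\bf Section~\ref{Bimodules}} and compute its
Grothendieck ring in {\bf Section~\ref{Categorification}}. {\bf Section~\ref{Multiplicities}} locates the rings
$R_n(\aaa)$ in type $B$, and {\bf Section~\ref{Geometry}} computes the cohomology of $M_{n,k}$.
{\bf Section~\ref{Conclusion}} discusses Lefschetz properties and open problems.

\section{Background}
\label{Background}

\subsection{Hecke algebras}
Fix a super Coxeter system $(W,S)$, and write $\leq$ for Bruhat order. Let $\Gamma$ be the multiplicative group of
Laurent monomials in $q$ and the $z_t$. Put $q_s := q$ for $s \in S_b$ and $q_t := z_t$ for $t \in S_f$.
For a word $\ii = (s_1, \dots, s_m)$ in $S$, put $q_{\ii} := q_{s_1} \cdots q_{s_m}$.
We choose a reduced word $\ww$ for each $w \in W$ and put $q_w := q_{\ww}$.

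The algebra $\HHH$ has a $\ZZ[\Gamma]$-basis $\{T_w\}$, with $T_u T_v = T_{uv}$ when lengths add and
$(T_s - q_s)(T_s + 1) = 0$. The {\em bar involution} is the ring automorphism which inverts the $T_s$ and the
elements of $\Gamma$. Let $b_s := 1 + T_s$ and $b_{\ii} := b_{s_1} \cdots b_{s_m}$, so that
$\overline{b_{\ii}} = q_{\ii}^{-1} b_{\ii}$.

The elements $H_w := q_w \overline{T_w}$ form a second basis, which is unitriangular with respect to $\{T_w\}$.
Since $H_s = b_s - q_s$ and $H_s b_s = b_s$, we have
\begin{equation}
\label{hecke-recursion}
H_v b_s = H_{vs} b_s = q_s H_v + H_{vs} \qquad \text{when $v < vs$.}
\end{equation}
Give $\HHH$ the $\ZZ[\Gamma]$-bilinear form $(H_v, H_w) := q_w \delta_{v,w}$. By \eqref{hecke-recursion}, right
multiplication by $b_s$ is self-adjoint.

\subsection{Graded bimodules}
Let $V$ be a reflection faithful real representation of the subgroup generated by $S_b$, with roots and
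coroots satisfying $\langle \alpha_s^{\vee}, \alpha_t \rangle = -2 \cos(\pi/m(s,t))$. One exists by
\cite[\S 2]{Soergel}. Let $R$ be the complexified polynomial ring of $V$, in which the roots are linear
forms. We grade $R$ by $\Gamma$, giving linear forms the degree $q$.
For $s \in S_b$, let $D_s(f) := (f - sf)/\alpha_s$. These operators square to zero and satisfy the braid
relations. For $t \in S_f$ we put $\alpha_t := 0$ and $D_t := 0$.

All bimodules are $\Gamma$-graded, and $\otimes$ between bimodules means $\otimes_R$. The shift $\gamma M$
is $M$ with all degrees multiplied by $\gamma \in \Gamma$. If $M$ is free as a left module, $\grk\, M \in \NN[\Gamma]$
is the sum of the degrees in a homogeneous basis. We write $\underline{M} := \CC \otimes_R M$.

Let $\chi: \Gamma \times \Gamma \to S^1$ be the symmetric bicharacter with
\begin{equation}
\chi(q, -) = 1, \qquad \chi(z_s, z_t) = - \exp(2 \pi \sqrt{-1}/m(s,t)).
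\end{equation}
In particular $\chi(z_t,z_t) = -1$. We evaluate $\chi$ on homogeneous elements through their degrees.
A {\em bimodule algebra} is a graded algebra with two graded homomorphisms from $R$ to its center, which give
its left and right actions. The tensor product of bimodule algebras is one again, with
\begin{equation}
\label{twisted-product}
(a \otimes b)(a' \otimes b') := \chi(b,a') \, aa' \otimes bb'.
\end{equation}
When there is one fermionic generator, this is the usual rule of signs.

\subsection{Superspace Vandermondes}
We use the following description of $R_n(\aaa)$.

\begin{lemma}
\label{annihilator-lemma}
Let $\xi_j := \sum_{i=1}^n x_i^j \theta_i$. The ring $R_n(\aaa)$ is the quotient of
$\QQ[\xx_n, \bm{\theta}_n]/\langle x_1^k, \dots, x_n^k \rangle$ by the kernel of multiplication by
$\xi := \xi_0 \xi_1 \cdots \xi_{k-1}$.
\end{lemma}

\begin{proof}
The monomial $\tau := x_1^{k-1} \cdots x_n^{k-1} \theta_1 \cdots \theta_n$ is alternating. Its annihilator under
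differentiation is $\langle x_1^k, \dots, x_n^k \rangle$. Since
\begin{equation*}
r! \, \xi = \sum_{w \in \symm_n} w \cdot (x_{r+1}^0 x_{r+2}^1 \cdots x_n^{k-1} \theta_{r+1} \cdots \theta_n),
\end{equation*}
differentiating $\tau$ by $\xi$ gives a nonzero multiple of $\Delta_n(\aaa)$. So $f$ annihilates
$\Delta_n(\aaa)$ exactly when $f \xi$ annihilates $\tau$.
\end{proof}

\section{Bimodules with anticommuting variables}
\label{Bimodules}

Soergel tells his bimodules apart by their supports. Supports cannot detect a fermionic generator, because it
acts trivially on $R$. We replace them by a family of operators indexed by $W$.

\subsection{A signed nil-Coxeter algebra}
Call a pair $\{s,t\} \subseteq S$ {\em mixed} if one member is bosonic and the other fermionic. Let $\NNN$ be the
algebra with generators $\partial_s$ for $s \in S$ and relations
\begin{equation}
\label{nil-relations}
\partial_s^2 = 0, \qquad \partial_s \partial_t \partial_s \cdots = \pm \, \partial_t \partial_s \partial_t \cdots
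\quad \text{($m(s,t) < \infty$ factors on each side).}
\end{equation}
The sign is $-$ exactly when the pair is mixed and $m(s,t) = 4$.

\begin{lemma}
\label{nil-lemma}
The algebra $\NNN$ has a basis $\{\partial_w : w \in W\}$. The product of the generators along a word is
$\pm \partial_w$ if the word is a reduced word for $w$, and is zero if the word is not reduced.
\end{lemma}

\begin{proof}
Let $\partial_w$ be the product along $\ww$. By Tits' solution of the word problem, only linear independence needs
proof. Fix a total order on the reflections of $W$. A reduced word $\ii$ determines the distinct reflections
$r_p = s_1 \cdots s_p \cdots s_1$. Let $\sg(\ii) := (-1)^N$, where $N$ counts the pairs $p < p'$ for which $r_p$
and $r_{p'}$ are out of order and are conjugate to the same fermionic generator.

A braid move for $\{s,t\}$ reverses $m(s,t)$ consecutive reflections and keeps the others. No fermionic generator
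is conjugate to another generator. So each fermionic member of $\{s,t\}$ changes $N$ by
$\binom{m(s,t)/2}{2}$ modulo $2$, and $\sg$ changes by exactly the sign in \eqref{nil-relations}.
The function on words which is $\sg$ on the reduced words for $w$ and zero elsewhere therefore descends to $\NNN$.
These functions separate the $\partial_w$.
\end{proof}

Write $\partial_u \partial_v = \sigma(u,v) \partial_{uv}$, where $\sigma(u,v) \in \{0, 1, -1\}$.

\subsection{The category}
Let $\CCC$ be the category of graded $R$-bimodules $M$ equipped with bimodule endomorphisms $\psi^w$ of degree $q_w$,
one for each $w \in W$. We require that $\psi^1 = \id$ and that almost all $\psi^w$ vanish.
By a {\em map} we mean a homogeneous bimodule homomorphism which commutes with every $\psi^w$. Maps span a graded
left $R$-module $\Hom^{\bullet}(M,N)$. The morphisms of $\CCC$ are the degree-preserving maps.

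On a tensor product we let
\begin{equation}
\label{coproduct}
\psi^w(a \otimes b) := \sum_{uv = w} \sigma(u,v) \, \chi(q_v, a) \, \psi^u(a) \otimes \psi^v(b).
\end{equation}
Since $\NNN$ is associative, $\CCC$ is monoidal. Its unit is $R$, with $\psi^w = 0$ for $w \neq 1$.
If $f$ is a map of degree $\gamma$, then \eqref{coproduct} shows that
\begin{equation}
(\id \otimes f)(a \otimes b) := a \otimes f(b) \quad \text{and} \quad
(f \otimes \id)(a \otimes b) := \chi(\gamma, b) \, f(a) \otimes b
\end{equation}
are maps. In particular $(\gamma M) \otimes N \cong \gamma(M \otimes N) \cong M \otimes (\gamma N)$.

\begin{defn}
\label{category-definition}
For $s \in S$, let $B_s := R[\rho_s]/\langle \rho_s^2 + \alpha_s \rho_s \rangle$, where $\rho_s$ has degree $q_s$.
We let $f \in R$ act on the right as multiplication by $f + D_s(f) \rho_s$. The operator $\psi^s$ is multiplication by
$\rho_s$, and $\psi^w = 0$ for $w \neq 1, s$. For a word $\ii$, let
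$B_{\ii} := B_{s_1} \otimes \cdots \otimes B_{s_m}$.

The category $\SSS$ is the full subcategory of $\CCC$ on the direct summands of finite direct sums of shifts of
the $B_{\ii}$.
\end{defn}

For bosonic $s$ we have $B_s = R \otimes_{R^s} R$, with $\rho_s = (1 \otimes \alpha_s - \alpha_s \otimes 1)/2$.
For fermionic $s$ we have $B_s = R \otimes_{\CC} \bigwedge(\rho_s)$. Morphism spaces in $\SSS$ are
finite-dimensional, so $\SSS$ is Krull--Schmidt.

Each $B_{\ii}$ is a bimodule algebra. It has a left basis of monomials
$\rho^e = \rho_{s_1}^{e_1} \otimes \cdots \otimes \rho_{s_m}^{e_m}$, where $e \in \{0,1\}^m$.
Comparing \eqref{coproduct} with \eqref{twisted-product}, we see that $\psi^w$ acts on $B_{\ii}$ as left
multiplication by
\begin{equation}
\label{psi-formula}
\psi^w_{\ii} := \sum_{e} (\text{coefficient of $\partial_w$ in
$\partial_{s_1}^{e_1} \cdots \partial_{s_m}^{e_m}$}) \, \rho^e.
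\end{equation}
Thus $\psi^v$ vanishes on $B_{\ww}$ unless $v \leq w$. If $\ii$ is any reduced word for $w$, then
$\psi^w_{\ii} = \pm \rho^{(1, \dots, 1)}$.

\subsection{Adjoints}
Let $\tr: B_{\ii} \to R$ extract the coefficient of $\rho^{(1,\dots,1)}$. For $c \in R$ we write $c^*$ for the
complex conjugate polynomial.

\begin{lemma}
\label{adjoint-lemma}
There are additive bijections $f \mapsto f^*$ from $\Hom^{\bullet}(B_{\ii}, B_{\jj})$ to
$\Hom^{\bullet}(B_{\jj}, B_{\ii})$ which reverse composition, satisfy $(cf)^* = c^* f^*$, and multiply degrees by
$q_{\ii} q_{\jj}^{-1}$. If $\psi^w f^* = 0$, then $f \psi^w = 0$.
\end{lemma}

\begin{proof}
The pairing $(a,b) \mapsto \tr(ab)$ on $B_{\ii}$ is perfect over $R$. Indeed, write
$B_{\ii} \otimes B_s = (B_{\ii} \otimes 1) \oplus (B_{\ii} \otimes \rho_s)$. The first summand is isotropic, and by
induction it pairs perfectly with the second in either order.

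Extend $*$ to $B_s$ by fixing $\rho_s$, and to tensor products by $(a \otimes b)^* := \chi(a,b) \, a^* \otimes b^*$.
As $\chi$ is symmetric and has modulus one, this is an antilinear antiautomorphism of $B_{\ii}$. It multiplies
$\rho^e$ by a nonzero scalar which depends only on the degree of $\rho^e$. So
$(\psi_{\ii}^w)^* = \kappa_w \psi_{\ii}^w$, with $\kappa_w \neq 0$ independent of $\ii$.
The perfect pairing $\langle a, b \rangle := \tr(a^* b)$ then satisfies
$\langle \psi^w a, b \rangle = \kappa_w \langle a, \psi^w b \rangle$ and
$\langle ac, b \rangle = \langle a, bc^* \rangle$ for $c \in R$.
Define $f^*$ by $\langle a, f^* b \rangle = \langle fa, b \rangle$. All of the assertions follow from these identities.
\end{proof}

\subsection{Braid morphisms}
This subsection contains the calculations which dictate Definition~\ref{super-definition}, the sign in
\eqref{nil-relations}, and the bicharacter $\chi$. Let $J \subseteq S$ generate a finite group $W_J$ with longest
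element $w_J$.

\begin{lemma}
\label{retraction-lemma}
Let $\ii$ be a reduced word for $w_J$, and let $E$ be a bimodule algebra with a left basis $\{e^w : w \in W_J\}$.
Suppose that $\varphi: E \to B_{\ii}$ is a homomorphism of bimodule algebras with $\varphi(e^w) = \psi^w_{\ii}$, and
that the pairing $\tr \, \varphi(aa')$ on $E$ is perfect. Let $\psi^w$ act on $E$ as left multiplication by $e^w$ for
$w \in W_J$, and as zero otherwise. Then $\varphi$ has a left inverse in $\CCC$.
\end{lemma}

\begin{proof}
Define $\pi: B_{\ii} \to E$ by requiring $\tr \, \varphi(a \pi(b)) = \tr(\varphi(a) b)$ for all $a \in E$.
Then $\pi$ preserves degree, is left $E$-linear, and satisfies $\pi \varphi = \id$.
\end{proof}

A {\em model} for $J$ is a bimodule algebra $E$, free of rank $|W_J|$ as a left module, with a homomorphism of
bimodule algebras $\varepsilon: E \to R$ and left $R$-linear operators $\partial_s$ of degree $q_s^{-1}$ for $s \in J$,
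such that
\begin{itemize}
\item[(M1)] the $\partial_s$ satisfy \eqref{nil-relations},
\item[(M2)] $a \mapsto a \otimes 1 + \partial_s(a) \otimes \rho_s$ is a homomorphism of bimodule algebras
$E \to E \otimes B_s$, and
\item[(M3)] $\underline{E}$ satisfies Poincar\'e duality, and only the scalars in $\underline{E}$ are killed by every
$\partial_s$.
\end{itemize}
If $J \subseteq S_b$, then $R \otimes_{R^{W_J}} R$ is a model, with $\partial_s = 1 \otimes D_s$ and with
$\varepsilon$ the multiplication. In this case $\underline{E}$ is the coinvariant ring of $W_J$.

\begin{lemma}
\label{model-lemma}
A model $E$ has a left basis $\{e^w : w \in W_J\}$ with the following property. For every word $\ii$ in $J$ there is a
homomorphism of bimodule algebras $\varphi_{\ii}: E \to B_{\ii}$ with $\varphi_{\ii}(e^w) = \psi^w_{\ii}$.
If $\ii$ is a reduced word for $w_J$, the pairing $\tr \, \varphi_{\ii}(aa')$ is perfect.
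\end{lemma}

\begin{proof}
Apply (M2) for the letters of $\ii$ from right to left, and then apply $\varepsilon$. By \eqref{psi-formula}, the
resulting homomorphism is
\begin{equation}
\label{taylor-formula}
\varphi_{\ii}(a) = \sum_e \varepsilon(\partial_{s_1}^{e_1} \cdots \partial_{s_m}^{e_m} a) \, \rho^e
= \sum_{w \in W_J} \varepsilon(\partial_w a) \, \psi_{\ii}^w.
\end{equation}
Given $0 \neq a \in \underline{E}$, choose $w$ of maximal length with $\partial_w a \neq 0$. By (M3), $\partial_w a$ is a
scalar. So $a \mapsto (\varepsilon(\partial_w a))_w$ is injective on $\underline{E}$. Comparing ranks and using the
graded Nakayama lemma, the functionals $\varepsilon \partial_w$ form a basis of the dual of $E$.
Let $\{e^w\}$ be the dual basis.

The top degree of $\underline{E}$ is spanned by $e^{w_J}$, and $\tr \, \varphi_{\ii}$ is the coefficient of $\pm e^{w_J}$
when $\ii$ is a reduced word for $w_J$. The pairing is perfect on $\underline{E}$ by (M3), and hence on $E$.
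\end{proof}

\begin{proposition}
\label{braid-proposition}
If $\ii$ and $\jj$ are reduced words for the same element, there is a morphism $\beta: B_{\ii} \to B_{\jj}$ with
$\beta(1) = 1$.
\end{proposition}

\begin{proof}
By Matsumoto's theorem we may assume that $\ii$ and $\jj$ are the two reduced words for $w_J$, where $J = \{s,t\}$.
It is enough to find one algebra $E$, with one basis, to which Lemma~\ref{retraction-lemma} applies for both words.
We then take $\beta$ to be the composite $B_{\ii} \to E \to B_{\jj}$.
If $s$ and $t$ are bosonic, we use Lemma~\ref{model-lemma} and the model above.

\smallskip
\noindent
{\bf Case 1:} {\em $s$ is bosonic and $t$ is fermionic.}
We again construct a model. If $m(s,t) = 4$, let
\begin{equation*}
E := (R \otimes_{R^s} R) \otimes_{\CC} {\textstyle\bigwedge}(\eta_0, \eta_1), \qquad \deg \eta_j = q^j z_t.
\end{equation*}
The map $\varepsilon$ kills the $\eta_j$ and multiplies the two copies of $R$. Let $\partial_s$ act as $D_s$ on the
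right copy of $R$, and let $y$ be $\alpha_s/2$ in that copy. Let $P$ and $Q$ be the right derivatives with respect to
$\eta_0$ and $\eta_1$, and put $\partial_t := P + yQ$.

For $s$, the homomorphism in (M2) sends $\eta_j$ to $\eta_j \otimes 1$. For $t$, it sends $\eta_j$ to
$\eta_j \otimes 1 + y^j \otimes \rho_t$. The operators $P$ and $Q$ anticommute, square to zero, and commute with $y$
and $\partial_s$. Also $\partial_s y \partial_s = \partial_s$. Hence $\partial_t^2 = 0$ and
$\partial_s \partial_t \partial_s = Q \partial_s$, so that
\begin{equation}
\label{sign-calculation}
\partial_t \partial_s \partial_t \partial_s = PQ \partial_s = - QP \partial_s = - \partial_s \partial_t \partial_s \partial_t.
\end{equation}
This is (M1). In $\underline{E} = \CC[y]/\langle y^2 \rangle \otimes \bigwedge(\eta_0,\eta_1)$ the kernel of $\partial_s$
is $\bigwedge(\eta_0,\eta_1)$. An element of this kernel which is killed by $\partial_t$ is killed by both $P$ and $Q$.
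This gives (M3). If $m(s,t) = 2$, we omit $\eta_1$ and put $\partial_t := P$.

\smallskip
\noindent
{\bf Case 2:} {\em $s$ and $t$ are fermionic.}
Write $m(s,t) = 2d$, $\ii = (st)^d$ and $\jj = (ts)^d$. The two actions of $R$ coincide on $B_{\ii}$ and on $B_{\jj}$,
and no signs occur in \eqref{psi-formula}. Put $\lambda := \exp(\pi \sqrt{-1}/d)$ and $\zeta := \lambda^2$. Then
\begin{equation*}
\chi(z_s,z_t) = -\lambda, \qquad \chi(z_s z_t, z_s) = \chi(z_s z_t, z_t) = \lambda, \qquad
\chi(z_s z_t, z_s z_t) = \zeta.
\end{equation*}
The coefficient of $\rho^e$ in $\psi^u_{\ii} \psi^v_{\ii}$ is a sum over the ways of dividing the subword selected by $e$
into a reduced word for $u$ and one for $v$. A division is weighted by the product of the values of $\chi$ on all pairs
in which a letter of $v$ precedes a letter of $u$. This coefficient depends only on the subword as a word in $s,t$.
It vanishes if the subword has two equal adjacent letters: they must go to different parts, and exchanging them
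negates the weight.

It follows that the $\psi^w_{\ii}$ span a subalgebra $E$ of $B_{\ii}$, and likewise for $\jj$. The two subalgebras have the
same structure constants, except possibly for the coefficients
$c_{\ii}(u,v) := \tr(\psi^u_{\ii} \psi^v_{\ii})$ and $c_{\jj}(u,v)$. These vanish unless the lengths of $u$ and $v$ add up
to $2d$. Assume that they do. If $u$ or $v$ is the identity, both coefficients are $1$.

Otherwise, suppose first that $u$ and $v$ start with the same letter. A division of $\ii$ exists only if this letter
is $s$, and it distributes the $d$ blocks $st$ between $u$ and $v$. The total weight is a Gaussian binomial
${d \brack i}_{\zeta}$ with $0 < i < d$. This is zero, since $\zeta$ has order $d$.

Now suppose that $u$ and $v$ start with different letters. In $\ii = s (ts)^{d-1} t$, the destinations of the first and
last letters are forced, and each block $ts$ goes entirely to $u$ or entirely to $v$. We obtain
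\begin{equation*}
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c}
u & v & c_{\ii}(u,v) \\ \hline
(st)^i & (ts)^{d-i} & \lambda^{d-i} {d-1 \brack i-1}_{\zeta} \\
(ts)^i & (st)^{d-i} & \lambda^{i} {d-1 \brack i}_{\zeta} \\
s(ts)^i & t(st)^{d-1-i} & {d-1 \brack i}_{\zeta} \\
t(st)^i & s(ts)^{d-1-i} & -\lambda^{d} {d-1 \brack i}_{\zeta}
\end{array}
\end{equation*}
Here $\lambda^d = -1$ and ${d-1 \brack i}_{\zeta} = (-1)^i \lambda^{-i(i+1)}$. So the first two values both equal
$(-1)^i \lambda^{-i^2}$, and the last two are equal and nonzero. Since $c_{\jj}$ is obtained from $c_{\ii}$ by exchanging $s$
and $t$, we get $c_{\ii} = c_{\jj}$. The two subalgebras are therefore isomorphic. The matrix $(c_{\ii}(u,v))$ has exactly one
nonzero entry in each row and column, so the pairing on $E$ is perfect.
\end{proof}

\section{The categorification theorem}
\label{Categorification}

\subsection{Leaves}
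Put $\delta_s := \rho_s + \alpha_s \in B_s$. Since $\rho_s \delta_s = 0$, there is a map $\delta: R \to B_s$ with
$\delta(1) = \delta_s$. There is also a homomorphism of bimodule algebras
\begin{equation*}
\nu: B_s \to B_s \otimes B_s, \qquad \nu(\rho_s) = \rho_s \otimes 1 + 1 \otimes \rho_s.
\end{equation*}
For bosonic $s$ it is $f \otimes g \mapsto f \otimes 1 \otimes g$. For fermionic $s$ it exists because
$\chi(z_s,z_s) = -1$. It is a morphism in $\CCC$ by \eqref{psi-formula}. We have
\begin{equation}
\label{cup-formula}
\nu(\delta_s) = \delta_s \otimes 1 + 1 \otimes \rho_s = \pm \rho_s \otimes 1 + 1 \otimes \delta_s,
\end{equation}
with the minus sign in the bosonic case.

We now attach to each word $\ii$ a finite family of maps $L: B_{\ww} \to B_{\ii}$, called its {\em leaves}.
The element $w \in W$ is the {\em type} of $L$. The empty word has one leaf, the identity of $R$.
Let $L$ be a leaf of $\ii$ whose type is $v$ or $vs$, where $v < vs$. Define
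$\widehat{L}: B_{\vv} \otimes B_s \to B_{\ii} \otimes B_s$ by
\begin{equation}
\widehat{L} := \begin{cases}
L \otimes \id & \text{if $L$ has type $v$,} \\
(L\beta \otimes \id) \circ (\id \otimes \nu) & \text{if $L$ has type $vs$.}
\end{cases}
\end{equation}
Then $L$ gives rise to two leaves of $\ii s$:
\begin{equation}
L^+ := \widehat{L} \circ \beta \ \text{ of type $vs$}, \qquad
L^- := \widehat{L} \circ (\id \otimes \delta) \ \text{ of type $v$}.
\end{equation}
Each $\beta$ here is a morphism from Proposition~\ref{braid-proposition}, passing between $\vv s$ and the chosen word for $vs$.

\begin{lemma}
\label{leaf-lemma}
Let $\ii$ be a word.
\begin{enumerate}
\item As $L$ runs over the leaves of $\ii$, the elements $L(1)$ form a left basis of $B_{\ii}$.
\item As $L$ runs over the leaves of a fixed type $w$, the elements $\psi^w L(1)$ are linearly independent over $R$.
\item If $h_w$ is the sum of the degrees of the leaves of type $w$, then $b_{\ii} = \sum_w h_w H_w$.
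\end{enumerate}
\end{lemma}

\begin{proof}
We pass from $\ii$ to $\ii s$. Write $M := B_{\ii}$. We have $L^+(1) = L(1) \otimes 1$. By \eqref{cup-formula}, $L^-(1)$ is a
nonzero scalar multiple of $L(1) \otimes \rho_s$ modulo $M \otimes 1$. This proves (1).
Part (3) follows from \eqref{hecke-recursion}, since $\deg L^+ = \deg L$ and $\deg L^- = q_s \deg L$.

For (2), fix $v < vs$ and put $\omega := \psi^v(1) \in B_{\vv}$. Then
\begin{equation*}
\psi^{vs} L^+(1) = \pm \widehat{L}(\omega \otimes \rho_s), \qquad \psi^v L^-(1) = \widehat{L}(\omega \otimes \delta_s).
\end{equation*}
Let $\eta$ be either $\rho_s$ or $\delta_s$, so that $M \otimes B_s = (M \otimes 1) \oplus (M \otimes \eta)$.
If $L$ has type $v$, then $\widehat{L}(\omega \otimes \eta)$ is a nonzero scalar multiple of $\psi^v L(1) \otimes \eta$.
If $L$ has type $vs$, we use $\nu(\eta) = \pm \rho_s \otimes 1 + 1 \otimes \eta$ to get
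\begin{equation*}
\widehat{L}(\omega \otimes \eta) \equiv \pm L\beta(\omega \otimes \rho_s) \otimes 1 = \pm \psi^{vs} L(1) \otimes 1
\pmod{M \otimes \eta}.
\end{equation*}
By induction, the elements $\widehat{L}(\omega \otimes \eta)$ for $L$ of these two types are linearly independent.
\end{proof}

\subsection{Morphism spaces}
Let $a = \sum_L c_L L(1) \in B_{\ii}$, and let $w$ be maximal among the types of the leaves with $c_L \neq 0$.
Since $\psi^w$ vanishes on $B_{\vv}$ unless $w \leq v$, Lemma~\ref{leaf-lemma} (2) shows that $\psi^w(a) \neq 0$.
For a lower order ideal $I \subseteq W$ and $M \in \SSS$, put
\begin{equation*}
F_I M := \{ a \in M \,:\, \psi^w(a) = 0 \text{ for all } w \notin I \}.
\end{equation*}
We have just shown that
\begin{equation}
\label{filtration-basis}
\text{$F_I B_{\ii}$ has as a left basis the $L(1)$ for which the type of $L$ lies in $I$.}
\end{equation}

\begin{proposition}
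\label{hom-proposition}
Let $L$ and $K$ run over pairs of leaves of $\ii$ and of $\jj$ which have the same type. The maps $L K^*$ form a left
basis of $\Hom^{\bullet}(B_{\jj}, B_{\ii})$, and
\begin{equation}
\label{hom-formula}
\grk \, \Hom^{\bullet}(B_{\jj}, B_{\ii}) = q_{\jj}^{-1} (b_{\ii}, b_{\jj}).
\end{equation}
If $f = \sum c_{L,K} L K^*$ and $w$ is maximal among the types with a nonzero coefficient, then $\psi^w f \neq 0$.
\end{proposition}

\begin{proof}
We begin with the last statement. The word $\ww$ has one leaf of type $w$, and it sends $1$ to $1$. Its other leaves
have smaller types. So there is a left linear functional $\phi$ on $B_{\ww}$ with $\psi^w(a) = \phi(a) \psi^w(1)$.
For $L$ of type $w$, put $g_L := \sum_K c_{L,K}^* K$. Then
\begin{equation*}
\psi^w f(a) = \sum_{L \text{ of type } w} \phi(g_L^* a) \, \psi^w L(1).
\end{equation*}
Suppose that $\psi^w f = 0$. By Lemma~\ref{leaf-lemma} (2) we have $\psi^w g_L^* = 0$ for each $L$.
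Lemma~\ref{adjoint-lemma} gives $g_L \psi^w = 0$. Evaluating at $1$, we find $\sum_K c_{L,K}^* \psi^w K(1) = 0$.
By Lemma~\ref{leaf-lemma} (2) again, all coefficients of type $w$ vanish. This is a contradiction.

The maps $L K^*$ are therefore linearly independent. By Lemmas~\ref{adjoint-lemma} and \ref{leaf-lemma} (3), their span has
the graded rank on the right side of \eqref{hom-formula}.

It remains to bound $\Hom^{\bullet}(B_{\jj}, B_{\ii})$ from above. To a map $f: M \otimes B_s \to N$ assign the map
\begin{equation*}
(f \otimes \id) \circ (\id \otimes \nu \delta): M \to N \otimes B_s.
\end{equation*}
By \eqref{cup-formula}, it determines $f(a \otimes \delta_s)$ and $f(a \otimes 1)$ for all $a \in M$. Since $1$ and
$\delta_s$ generate $B_s$ as a right module, the assignment is injective. It multiplies degrees by $q_s$.
Repeating it, we embed $q_{\jj} \Hom^{\bullet}(B_{\jj}, B_{\ii})$ in $\Hom^{\bullet}(R, B_{\ii \jj'})$, where $\jj'$ is the
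reverse of $\jj$. Evaluation at $1$ embeds this in turn in $F_{\{1\}} B_{\ii \jj'}$. By \eqref{filtration-basis}, the last module
is free of graded rank $(b_{\ii} b_{\jj'}, 1) = (b_{\ii}, b_{\jj})$. The two bounds agree in every degree.
\end{proof}

\subsection{Indecomposable objects}
Let $[\SSS]$ be the split Grothendieck ring of $\SSS$. The shifts make it a $\ZZ[\Gamma]$-algebra.

\begin{theorem}
\label{main-theorem}
Let $(W,S)$ be a super Coxeter system.
\begin{enumerate}
\item For each $w \in W$ there is an indecomposable object $U_w$ such that $B_{\ww}$ is the direct sum of $U_w$ and of
shifts of objects $U_v$ with $v < w$. Every indecomposable object of $\SSS$ is isomorphic to $\gamma U_w$ for a unique
pair $(\gamma, w)$.
\item There is an isomorphism of $\ZZ[\Gamma]$-algebras $\ch: [\SSS] \to \HHH$ with $\ch(B_s) = 1 + T_s$.
\item The elements $C_w := \ch(U_w)$ form a basis of $\HHH$ with
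\begin{equation*}
\overline{C_w} = q_w^{-1} C_w, \qquad C_w \in T_w + \sum_{v < w} \NN[\Gamma] \, T_v, \qquad
C_u C_v \in \sum_{w} \NN[\Gamma] \, C_w.
\end{equation*}
\item If $w$ lies in the subgroup generated by $S_b$, then $C_w = \sum_v P_{v,w}(q) T_v$, where the $P_{v,w}$ are
Kazhdan--Lusztig polynomials.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The image of $\psi^w$ on $B_{\ww}$ is free of rank one. So in a decomposition of $B_{\ww}$ into indecomposables,
$\psi^w$ is nonzero on exactly one summand. Call it $U_w$. We recover $w$ from $\gamma U_w$ as the largest element
with $\psi^w \neq 0$, and then $\gamma$ from the image of $\psi^w$.

Let $M$ be an indecomposable summand of some $B_{\ii}$. By Proposition~\ref{hom-proposition}, the identity of $M$ is a sum
of morphisms, each of which factors through a shift of some $B_{\ww}$. The endomorphism ring of $M$ is local, so one of
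them is invertible. Hence $M$ is a summand of a shift of some $B_{\ww}$.

Suppose now that $M$ is a summand of $B_{\ww}$ on which $\psi^w$ vanishes. By the last statement of
Proposition~\ref{hom-proposition}, the idempotent defining $M$ involves only types $v < w$. The same argument then makes
$M$ a summand of a shift of $B_{\vv}$ for some $v < w$. Induction on Bruhat order finishes the proof.

(2) For $M \in \SSS$ put $G_w M := F_{\leq w} M / F_{< w} M$. This is an additive functor. By
\eqref{filtration-basis} its values are graded summands of free left modules, and so are free. Define
\begin{equation}
\label{character-definition}
\ch(M) := \sum_{w \in W} \grk(G_w M) \, H_w.
\end{equation}
Lemma~\ref{leaf-lemma} (3) gives $\ch(B_{\ii}) = b_{\ii}$. By (1), the classes of the $B_{\ww}$ form a basis of $[\SSS]$.
So $\ch$ is multiplicative, and it takes this basis to the basis $\{b_{\ww}\}$ of $\HHH$.

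(3) By (1), $C_w - T_w$ is a combination of the $T_v$ with $v < w$. The structure constants are positive because they
are the multiplicities in $U_u \otimes U_v$.

Lemma~\ref{adjoint-lemma} defines a contravariant additive equivalence which sends $\gamma B_{\ii}$ to
$\gamma^{-1} q_{\ii}^{-1} B_{\ii}$. It extends to sums and summands, and induces the bar involution on $\HHH$. So
$\overline{C_w}$ is the class of an indecomposable object. Its leading term is $q_w^{-1} T_w$, so it is
$q_w^{-1} C_w$. Finally, \eqref{character-definition} gives
\begin{equation*}
C_w = q_w \overline{C_w} = \sum_v q_w q_v^{-1} \, \overline{\grk(G_v U_w)} \, T_v,
\end{equation*}
and these coefficients lie in $\NN[\Gamma]$.

(4) For bosonic words, \eqref{hom-formula} is Soergel's formula \cite[Thm.~5.15]{Soergel} for the graded rank of the space
of all bimodule homomorphisms. So every such homomorphism commutes with the $\psi^v$, and $U_w$ is the indecomposable
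Soergel bimodule. Its class is the Kazhdan--Lusztig element by \cite{EWHodge}.
\end{proof}

\begin{example}
In type $B_2$, let $s$ be bosonic and $t$ fermionic, with parameters $q$ and $z$. If $w$ has length at most $3$, then
\eqref{hom-formula} shows that $B_{\ww}$ has only scalar endomorphisms, so $C_w = b_{\ww}$. For the longest element $w_0$
we have $C_{w_0} = \sum_w T_w$ and
\begin{equation*}
b_s b_t b_s b_t = C_{w_0} + (q + z) \, C_{st}.
\end{equation*}
\end{example}

\section{Vandermondes and multiplicity spaces}
\label{Multiplicities}

Let $W$ be the group of signed permutations of $\{1, \dots, k\}$, with longest element $w_0$. The generators
$s_1, \dots, s_{k-1}$ of $\symm_k$ are bosonic. The generator $s_0$, which negates $1$, is fermionic with parameter $z$.
We take $R = \CC[y_1, \dots, y_k]$ and $\alpha_{s_i} = y_i - y_{i+1}$.

\subsection{The model of type $B$}
Put
\begin{equation}
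A := R \otimes_{R^{\symm_k}} R, \qquad E := A \otimes_{\CC} {\textstyle\bigwedge}(\xi_0, \dots, \xi_{k-1}), \qquad
\deg \xi_j = q^j z.
\end{equation}
We know that $A$ is a model for $S_b$. On $E$, let $\partial_{s_i}$ act through $A$ for $i \geq 1$. Let
$\partial_{s_0} := \sum_j y_1^j \, \partial/\partial \xi_j$, using right derivatives and the right copy of $R$.
Let $\varepsilon$ kill the $\xi_j$.

\begin{lemma}
The algebra $E$ is a model for $S$.
\end{lemma}

\begin{proof}
Condition (M2) holds as in Case 1 of Proposition~\ref{braid-proposition}. The operator $\partial_{s_0}$ squares to zero
and commutes with $\partial_{s_i}$ for $i \geq 2$. Expanding each $y_1^j$ in the basis $\{1, y\}$ of $R$ over $R^{s_1}$,
where $y = \alpha_{s_1}/2$, we can write $\partial_{s_0} = P + yQ$. The operators $P$ and $Q$ have the properties used in
\eqref{sign-calculation}, which gives (M1).

The common kernel of $\partial_{s_1}, \dots, \partial_{s_{k-1}}$ on $\underline{E}$ is $\bigwedge(\xi_0, \dots, \xi_{k-1})$.
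The elements $1, y_1, \dots, y_1^{k-1}$ are linearly independent in the coinvariant ring $\underline{A}$. So an element of
this kernel which is killed by $\partial_{s_0}$ is killed by each $\partial/\partial \xi_j$, and (M3) holds.
\end{proof}

By Lemma~\ref{model-lemma}, $E$ acts on each $B_{\ii}$, with $e^w$ acting as $\psi^w$. So $\SSS$ is a full subcategory of
the category of graded $E$-modules. By the construction of $\varphi_{\ii}$, the element $\varphi_{\ii}(\xi_j)$ is the sum of
the terms $1 \otimes \cdots \otimes y_1^j \rho_{s_0} \otimes \cdots \otimes 1$, one for each letter $s_0$ of $\ii$.
This is the description of $\SSS$ given in Section~\ref{Introduction}.

By Lemma~\ref{retraction-lemma}, $A$ and $E$ are objects of $\SSS$. Each is generated by $1$, and so has only scalar
endomorphisms. Thus $E = U_{w_0}$, and $A$ is the indecomposable object attached to the longest element of $\symm_k$.
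By Theorem~\ref{main-theorem} (4), the class of $A$ is $C := \sum_{w \in \symm_k} T_w$.

\subsection{The multiplicity of the longest element}
For $M \in \SSS$, we call the quotient of $\underline{M}$ by the kernel of $\psi^{w_0}$ the {\em multiplicity space} of
$U_{w_0}$ in $M$. This space is zero for $M = U_w$ with $w \neq w_0$, and it is spanned by $1$ for $M = E$.
So its Hilbert series is the graded multiplicity of $U_{w_0}$ in $M$, which is the coefficient of $T_{w_0}$ in $\ch(M)$.

Consider the $E$-module
\begin{equation}
Z_n := A[\xx_n, \bm{\theta}_n] \, \big/ \, \big\langle (x_i - y_1) \cdots (x_i - y_k) \,:\, 1 \leq i \leq n \big\rangle,
\end{equation}
on which $\xi_j$ acts as multiplication by $\sum_i x_i^j \theta_i$. The group $\symm_n$ acts on it by automorphisms.
We write $[k-1]!_q := \prod_{i=1}^{k-1} (1 + q + \cdots + q^{i-1})$.

\begin{theorem}
\label{multiplicity-theorem}
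The module $Z_n$ lies in $\SSS$, and the multiplicity space of $U_{w_0}$ in $Z_n$ is $\CC \otimes_{\QQ} R_n(\aaa)$.
Consequently $\Hilb(R_n(\aaa); q, z)$ is the coefficient of $T_{w_0}$ in
\begin{equation}
\label{hilbert-formula}
([k-1]!_q)^{-n} \, C \, (b_{s_0} C)^n.
\end{equation}
\end{theorem}

\begin{proof}
The object $A \otimes (B_{s_0} \otimes A)^{\otimes n}$ is the algebra
\begin{equation*}
R \otimes_{R^{\symm_k}} R[\theta_1] \otimes_{R^{\symm_k}} \cdots \otimes_{R^{\symm_k}} R[\theta_n] \otimes_{R^{\symm_k}} R.
\end{equation*}
Let $x_i$ be the variable $y_1$ of the factor $R[\theta_i]$. Then $\xi_j$ acts by $\sum_i x_i^j \theta_i$.
Now $R$ is free of graded rank $[k-1]!_q$ over
$R^{\symm_k}[y_1] \cong R^{\symm_k}[x]/\langle (x - y_1) \cdots (x - y_k) \rangle$. So our object is a direct sum of shifts
of $Z_n$, with graded multiplicity $([k-1]!_q)^n$. Hence $Z_n \in \SSS$, and its class is \eqref{hilbert-formula}.

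We have $\underline{Z_n} = \underline{A} \otimes_{\CC} \CC[\xx_n, \bm{\theta}_n]/\langle x_1^k, \dots, x_n^k \rangle$.
The element $e^{w_0}$ spans the top degree of $\underline{E}$. It therefore acts on $\underline{Z_n}$ as the product of a
generator of the top degree of $\underline{A}$ with $\xi_0 \cdots \xi_{k-1}$. Now apply Lemma~\ref{annihilator-lemma}.
\end{proof}

Consider walks on the cube $\{0,1\}^k$ in which a step consists of choosing a coordinate and then either flipping it or
leaving it alone. Let $N(n,d)$ be the number of $n$-step walks from the origin to a fixed vertex with $d$ ones.
Looking at the last step gives
\begin{equation}
\label{walk-recursion}
N(n,d) = d \, N(n-1,d-1) + k \, N(n-1,d) + (k-d) \, N(n-1,d+1).
\end{equation}
We recover the dimension formula of \cite{RW2} in the form that we need.

\begin{corollary}
\label{dimension-corollary}
We have $\dim R_n(\aaa) = N(n,k) = 2^{n-k} \, k! \, \Stir(n,k)$.
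\end{corollary}

\begin{proof}
At $q = z = 1$, the coefficient of $T_{w_0}$ in $C(b_{s_0} C)^n$ counts the factorizations
\begin{equation*}
w_0 = v_1 s_0^{e_1} v_2 \cdots v_n s_0^{e_n} v_{n+1}, \qquad v_i \in \symm_k, \quad e_i \in \{0,1\}.
\end{equation*}
Such a factorization gives the walk whose $i$th step chooses the coordinate $v_1 \cdots v_i(1)$ and flips it when
$e_i = 1$. Every walk ending at $(1, \dots, 1)$ arises from exactly $(k-1)!^n$ factorizations. To count these walks, choose a
surjection from the steps to the coordinates, and flip each coordinate an odd number of times.
\end{proof}

\section{Vandermondes and unitary reflections}
\label{Geometry}

Let $Y_n := (\PP^{k-1} \times S^1)^n$, and let $\mu_n: Y_n \to U(k)$ be the product of the $n$ reflections. With rational
coefficients,
\begin{equation}
\label{ambient-cohomology}
H^{\bullet}(Y_n) = \QQ[\xx_n, \bm{\theta}_n]/\langle x_1^k, \dots, x_n^k \rangle,
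\end{equation}
where $x_i = c_1(\ell_i^*)$ and $\theta_i \in H^1$ comes from the $i$th circle. For $g \in U(k)$, let $d(g)$ be the rank of
$g - 1$. Thus $M_{n,k}$ is the fiber of $\mu_n$ over an element with $d(g) = k$.

\subsection{The fibers of the product map}

\begin{lemma}
\label{fiber-lemma}
Every $g$ with $d(g) = k$ is a regular value of $\mu_n$. For any $g \in U(k)$ we have
\begin{equation*}
\dim H^{\bullet}(\mu_n^{-1}(g)) \leq N(n, d(g)).
\end{equation*}
\end{lemma}

\begin{proof}
Give $\CC^k \oplus \CC^k$ the Hermitian form $|v|^2 - |v'|^2$. Its maximal isotropic subspaces are the graphs
$\Lambda_g$ of the elements $g \in U(k)$. Let $\Lambda$ be the graph of the identity, so that
$\dim(\Lambda_g \cap \Lambda) = k - d(g)$. Two unitary maps $g$ and $g'$ agree on $\ell^{\perp}$ exactly when
$g' = g \varrho(\ell,u)$ for some $u$. Taking the graphs of partial products therefore identifies $Y_n$ with the
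manifold of chains
\begin{equation}
\label{chains}
\Lambda = \Lambda^0 \supset \Pi^1 \subset \Lambda^1 \supset \cdots \supset \Pi^n \subset \Lambda^n
\end{equation}
of isotropic subspaces with $\dim \Lambda^i = k$ and $\dim \Pi^i = k-1$. The map $\mu_n$ records $\Lambda^n$.

The stabilizer of $\Lambda$ in $U(k,k)$ acts on chains, and $\mu_n$ is equivariant. By Witt's theorem, its orbits on $U(k)$
are the level sets of $d$. So $\mu_n$ is a fiber bundle over each level set. The level set $d = k$ is open. By Sard's theorem
it contains a regular value, and so it consists of regular values.

We prove the inequality by induction on $n$, the case $n = 0$ being clear. Fix $g$, and put $d := d(g)$. Project the fiber
to the space of pairs $(\Pi, \Lambda') = (\Pi^n, \Lambda^{n-1})$ with $\Lambda_g \supset \Pi \subset \Lambda'$. This space is
$\PP^{k-1} \times S^1$, the first factor recording $\Pi$.

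For fixed $\Pi$ we have $\dim(\Pi^{\perp} \cap \Lambda) = \dim(\Pi \cap \Lambda) + 1$. So the circle of choices of $\Lambda'$
has one special point $\Pi + (\Pi^{\perp} \cap \Lambda)$, which meets $\Lambda$ in dimension $\dim(\Pi \cap \Lambda) + 1$.
Every other point meets $\Lambda$ in $\Pi \cap \Lambda$.

The hyperplanes $\Pi$ which contain $\Lambda_g \cap \Lambda$ form a $\PP^{d-1}$. We divide it into $d$ cells, and its
complement in $\PP^{k-1}$ into $k-d$ cells. Over each of these cells, the special points form one cell and the other points
form another. Write $\Lambda' = \Lambda_{g'}$. Over $\PP^{d-1}$, the value of $d(g')$ is $d-1$ on the special cells and $d$ on
the others. Over the complement, it is $d$ on the special cells and $d+1$ on the others.

A bundle over a cell is trivial, so the preimage of each cell is its product with a fiber $\mu_{n-1}^{-1}(g')$.
The total dimension of compactly supported cohomology is subadditive over this stratification. The inequality now follows
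from \eqref{walk-recursion}.
\end{proof}

\subsection{The cohomology of $M_{n,k}$}
The braid group on $n$ strands acts on $M_{n,k}$ by {\em Hurwitz moves}. The $i$th generator replaces
$(\ell_i, u_i, \ell_{i+1}, u_{i+1})$ with $(\varrho(\ell_i,u_i) \ell_{i+1}, u_{i+1}, \ell_i, u_i)$.

\begin{theorem}
\label{geometry-theorem}
The space $M_{n,k}$ is a closed oriented manifold of dimension $n(2k-1) - k^2$. Restriction from $Y_n$ induces a ring
isomorphism
\begin{equation*}
R_n(\aaa) \cong H^{\bullet}(M_{n,k}; \QQ),
\end{equation*}
under which the Hurwitz action becomes the action of $\symm_n$. Forgetting $u_1, \dots, u_n$ defines a map
$M_{n,k} \to X_{n,k}$ which identifies $H^{\bullet}(X_{n,k};\QQ)$ with the part of $\theta$-degree zero.
\end{theorem}

\begin{proof}
By Lemma~\ref{fiber-lemma}, $M_{n,k}$ is a regular fiber of a map between closed oriented manifolds. This gives the first
statement. It also shows that the class dual to $M_{n,k}$ in $Y_n$ is the pullback of the class of a point of $U(k)$.

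The Hopf algebra $H^{\bullet}(U(k))$ is an exterior algebra on primitive classes of degrees $1, 3, \dots, 2k-1$. They can be
chosen to pull back to $\theta, x\theta, \dots, x^{k-1}\theta$ under $\varrho: \PP^{k-1} \times S^1 \to U(k)$
\cite[Ch.~IV]{SE}. Being primitive, they pull back under $\mu_n$ to the elements $\xi_j = \sum_i x_i^j \theta_i$.
So the class dual to $M_{n,k}$ is a nonzero multiple of $\xi = \xi_0 \cdots \xi_{k-1}$.

If $f \in H^{\bullet}(Y_n)$ restricts to zero on $M_{n,k}$, then $f\xi = 0$ by the projection formula. By
Lemma~\ref{annihilator-lemma}, the image of the restriction map therefore surjects onto $R_n(\aaa)$. But
Lemma~\ref{fiber-lemma} and Corollary~\ref{dimension-corollary} give
\begin{equation*}
\dim H^{\bullet}(M_{n,k}) \leq N(n,k) = \dim R_n(\aaa).
\end{equation*}
So restriction is onto, and its kernel is that of the projection to $R_n(\aaa)$.

The line bundles $\varrho(\ell_i,u_i) \ell_{i+1}$ and $\ell_{i+1}$ are isomorphic. Hence the $i$th Hurwitz move exchanges
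$x_i$ with $x_{i+1}$ and $\theta_i$ with $\theta_{i+1}$. Finally, a vector orthogonal to all of the $\ell_i$ is fixed by $g$,
so the $\ell_i$ span $\CC^k$. The ring $H^{\bullet}(X_{n,k})$ is generated by the classes $c_1(\ell_i^*)$, with relations
$x_1^k, \dots, x_n^k$ and the top $k$ elementary symmetric polynomials \cite{PR}. These relations generate the annihilator of
$\Delta_n(\aaa)$ in $\QQ[\xx_n]$ \cite[\S 3]{RW}.
\end{proof}

Since the cup product respects the bigrading, the bigraded duality of $R_n(\aaa)$ is ordinary Poincar\'e duality on $M_{n,k}$.

\section{Conclusion}
\label{Conclusion}

\subsection{Lefschetz properties}
Rhoades and Wilson conjectured that the array of bigraded dimensions of $R_n(\aaa)$ has unimodal rows and columns. They
suggested that a linear form in the $x$-variables might act with maximal rank along each row \cite[\S 6.3]{RW}.
We do not settle the conjecture, but such a form need not exist.

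Take $n = 5$ and $k = 3$. By the table in \cite[\S 6.3]{RW}, the top bidegree is $(7,2)$, and the pieces of bidegrees
$(3,1)$ and $(4,1)$ both have dimension $77$. For any linear form $l$, the pairing $(f,f') \mapsto l f f'$ on the first
of these pieces is alternating. Since $77$ is odd, it is degenerate. By Poincar\'e duality, multiplication by $l$ from
bidegree $(3,1)$ to bidegree $(4,1)$ is neither injective nor surjective.

\subsection{The basis $\{C_w\}$}
The leaves make each $C_w$ computable by linear algebra, but we have no analogue of the Kazhdan--Lusztig recursion.

\begin{problem}
Characterize the basis $\{C_w\}$ inside $\HHH$, at least in type $B$.
\end{problem}

In types $F_4$ and $\widetilde{F}_4$ no generator can be fermionic, since each is conjugate to another one. In type
$\widetilde{G}_2$ the only candidate forms a mixed pair with label $6$.

\begin{problem}
Do the two-parameter Hecke algebras of these three types have categorifications in characteristic zero with the properties
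in Theorem~\ref{main-theorem} (1) and (2)?
\end{problem}

\end{document}
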